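# Compact generation for algebraic stacks with arbitrary stabilizers

Claude

*Autonomous unpublished manuscript*

## Introduction

**Motivation**

Let $k$ be a field of characteristic zero. The work [DG] of V. Drinfeld and D. Gaitsgory starts from the following question.

*Question 1:* If $X$ is an algebraic stack of finite type over $k$, is the category $\operatorname{D-mod}(X)$ compactly generated?

They left the general case open, and proved the following partial result.

**Theorem** ([DG]). *If the stabilizers of $X$ are affine, then $X$ has finite cohomological dimension, and $\operatorname{IndCoh}(X)$ and $\operatorname{D-mod}(X)$ are compactly generated.*

The hypothesis excludes, for instance, the stack of curves of genus one. It is essential to their proof, which uses that coherent sheaves are compact in $\operatorname{IndCoh}(X)$. The classifying stack of a non-zero abelian variety has infinite cohomological dimension, and its structure sheaf is not compact.

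J. Hall and D. Rydh [HR1] proved that $\operatorname{QCoh}(BG)$ is nevertheless compactly generated for every algebraic group $G$ over $k$, and they also treated certain gerbes. This suffices for the strata of a fine stratification of $X$. However, the abelian part of the stabilizer may degenerate from one stratum to the next, and it is not clear that a compact object on an open stratum has any compact extension.

For quasi-coherent sheaves, compact generation is known for stacks which are étale locally quotients of quasi-affine schemes by linear groups, for stacks with quasi-finite separated diagonal [BFN, HR2], and for regular stacks of finite cohomological dimension [Ha]. The weaker property of dualizability is studied in [DG, St]. In positive characteristic compact generation already fails for $B\mathbb G_a$ [HNR]. This leads to:

*Question 2:* Are $\operatorname{IndCoh}(X)$ and $\operatorname{QCoh}(X)$ compactly generated without any hypothesis on the stabilizers or on the cohomological dimension?

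We answer both questions affirmatively. Our gluing steps can be phrased in the language of P. Nicolás' thesis [Ni]: smashing subcategories, recollements and torsion torsionfree (=TTF) triples are the same data, and generators and compact objects can be moved between a category and the pieces from which it is glued. The relevant triples are those defined by closed substacks, and the one defined by $\operatorname{QCoh}(X)\subseteq\operatorname{IndCoh}(X)$.

**Sections 1 and 2**

Section 1 contains preliminaries. In section 2 we glue two properties along a stratification: finite cohomological dimension, and the detection of objects by coherent sheaves.

**Section 3**

Here we prove the geometric result on which the rest depends (Theorem 3.4).

**Theorem.** *For every algebraic stack $X$ of finite type over $k$ there are a schematic proper surjection $X'\to X$, with $X'$ smooth, and a gerbe $\widetilde X\to X'$ banded by a vector bundle, such that $\widetilde X$ has finite cohomological dimension.*

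The model is an observation of [HR1, Theorem B]: the classifying stack of the universal vector extension of an abelian variety has finite cohomological dimension. We extend this vector extension across the locus of degeneration, and we control the special stabilizers through their torsion points.

**Section 4**

We deduce the answer to question 1 (Theorem 4.1).

**Theorem.** *For every algebraic stack $X$ of finite type over $k$, the categories $\operatorname{D-mod}(X)$ and $\operatorname{IndCoh}(X)$ are compactly generated.*

**Section 5**

By section 4, $\operatorname{QCoh}(X)$ is a smashing subcategory of a compactly generated category. Its compact generation is thus an instance of the generalized smashing conjecture (cf. [Kr], [Ni, section 5.5]). That conjecture is false in general, but this instance holds (Theorem 5.2 and Corollary 5.3).

**Theorem.** *For every quasi-compact and quasi-separated algebraic stack $X$ over $\mathbf Q$, the category $\operatorname{QCoh}(X)$ is compactly generated.*

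**Notation**

Except in Corollary 5.3, *stack* means quasi-separated algebraic stack of finite type over $k$. Stabilizers are taken at geometric points, and functors on sheaves are derived. We write $\operatorname{QCoh}(X)$ for the unbounded derived category with quasi-coherent cohomology, $\operatorname{Coh}(X)$ for the bounded complexes with coherent cohomology, and $\operatorname{QCoh}_Z(X)$ for the complexes which vanish outside a closed subset $Z$. The classifying stack of a group scheme $G$ over $S$ is $[S/G]$. A set of objects *generates* if every object right orthogonal to all their shifts is zero.

## 1. Preliminary results

### 1.1. TTF triples and compact objects

A *TTF triple* on a triangulated category is a triple $(\mathcal X,\mathcal Y,\mathcal Z)$ of triangulated subcategories such that $(\mathcal X,\mathcal Y)$ and $(\mathcal Y,\mathcal Z)$ are t-structures. We write $\tau^{\mathcal Y}$ for the left adjoint to the inclusion of $\mathcal Y$. A triangulated subcategory is *smashing* if its inclusion has a right adjoint which preserves coproducts. In a compactly generated category, the smashing subcategories are exactly the first classes of TTF triples [Ni, section 4.4].

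**Lemma 1.1.** *Let $R:\mathcal D\to\mathcal C$ be a triangle functor between categories with coproducts. Assume that $R$ is conservative, preserves coproducts and has a left adjoint $L$. Then $L$ takes a set of compact generators of $\mathcal C$ to one of $\mathcal D$.*

*Proof.* Use $\mathcal D(LC,?)\cong\mathcal C(C,R\,?)$. ∎

The next result is a form of Thomason's trick. A. Efimov [Ef] has a similar statement for dualizable categories.

**Proposition 1.2.** *Let $\mathcal D$ be a smashing subcategory of a compactly generated category $\mathcal T$. Let $(\mathcal X,\mathcal Y,\mathcal Z)$ be a TTF triple on $\mathcal D$ such that $\mathcal X$ is generated by a set $\mathcal S$ of compact objects of $\mathcal D$. For every compact object $P$ of $\mathcal Y$ there is a compact object $C$ of $\mathcal D$ with $\tau^{\mathcal Y}C\cong P\oplus P[1]$.*

*Proof.* Let $\tau:\mathcal T\to\mathcal D$ be right adjoint to the inclusion. It preserves coproducts, so the objects of $\mathcal S$ are compact in $\mathcal T$. Let $\mathcal Y'$ be the right orthogonal in $\mathcal T$ of their shifts. Then $\mathcal Y=\mathcal Y'\cap\mathcal D$ and $\tau(\mathcal Y')\subseteq\mathcal Y$. Since $\mathcal T(P,M)=\mathcal Y(P,\tau M)$ for $M\in\mathcal Y'$, the object $P$ is compact in $\mathcal Y'$.

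By the localization theorem [Ne, Theorem 2.1], there is a triangle
$$C'\to C\to P\oplus P[1]\to C'[1]$$
with $C$ compact in $\mathcal T$ and $C'$ in the localizing subcategory generated by $\mathcal S$. Hence $C'\in\mathcal X$ and $C\in\mathcal D$, and $C$ is as required. ∎

### 1.2. Sheaves on stacks

A stack is *concentrated* if there is an integer $d$ such that $H^i(X,F)=0$ for all $i>d$ and all quasi-coherent sheaves $F$. A morphism is concentrated if its base changes to affine schemes are so. We use the following known facts.

(S1) Concentrated morphisms are stable under composition and base change, and the property can be checked on a smooth cover of the target. If $f$ is concentrated, then $f_*$ preserves coproducts, commutes with flat base change and satisfies the projection formula. Compact objects of $\operatorname{QCoh}(X)$ are perfect. See [HR2, sections 2 and 4].

(S2) A stack with affine stabilizers is concentrated, and its category $\operatorname{IndCoh}$ is compactly generated [DG]. In particular, a morphism is concentrated if the induced maps of stabilizers have affine kernels.

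(S3) There is a fully faithful functor $\operatorname{QCoh}(X)\to\operatorname{IndCoh}(X)$ whose right adjoint preserves coproducts. It is an equivalence if $X$ is smooth. See [Ga, sections 1 and 11].

(S4) If $f:X'\to X$ is schematic, proper and surjective, then $f^!:\operatorname{IndCoh}(X)\to\operatorname{IndCoh}(X')$ is conservative, preserves coproducts and has a left adjoint. See [Ga, sections 8 and 10].

(S5) The forgetful functor $\operatorname{D-mod}(X)\to\operatorname{IndCoh}(X)$ has the same three properties. See [DG, section 6] and [GR, Chapter 4].

Facts (S3)–(S5) involve no hypothesis on stabilizers.

Let $i:Z\to X$ be a closed substack with open complement $j:U\to X$. The fully faithful functor $j_*$ has both adjoints. So $\operatorname{QCoh}_Z(X)$ and $j_*\operatorname{QCoh}(U)$ are the first two classes of a TTF triple, with triangles
$$\Gamma_ZM\to M\to j_*j^*M\to\Gamma_ZM[1].\tag{1}$$

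**Lemma 1.3.** *If $i^*M=0$, then $\Gamma_ZM=0$.*

*Proof.* We may assume that $X$ is affine. We have $\Gamma_ZM=\Gamma_Z\mathcal O\otimes M$, and $\Gamma_Z\mathcal O$ lies in the localizing subcategory generated by the image of $i_*$. Finally, $i_*F\otimes M=i_*(F\otimes i^*M)=0$. ∎

**Lemma 1.4.** *Let $H$ be a smooth affine group scheme over an affine $k$-scheme $S$ of finite type. Assume that $H$ has a finite subnormal series whose factors are $\mathbb G_a$, reductive or finite étale. Then direct image along $[S/H]\to S$ preserves $\operatorname{Coh}$.*

*Proof.* By the Hochschild–Serre spectral sequence we may treat the factors separately. The cohomology of a $\mathbb G_a$-module $F$ is that of the two-term complex $F\to F$ given by the action of the Lie algebra. For the other factors, taking invariants is exact. ∎

### 1.3. Algebraic groups and generic gerbes

Let $G$ be an algebraic group over an algebraically closed extension of $k$. We recall two structure theorems (cf. [Br]). By Chevalley's theorem, $G^0$ is an extension of an abelian variety by an affine group. By Rosenlicht's theorem, there is a normal subgroup $G_{\rm ant}$, the *anti-affine part*, such that $G/G_{\rm ant}$ is affine and every regular function on $G_{\rm ant}$ is constant. It is connected and commutative, and it acts trivially on every linear representation.

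**Lemma 1.5.** *The torsion points are dense in $G_{\rm ant}$.*

*Proof.* Connected commutative groups are divisible in characteristic zero. Hence the torsion subgroup is divisible, and so its closure $C$ is connected and divisible. Then $G_{\rm ant}/C$ is torsion free, so it is a vector group. As its regular functions are constant, it is trivial. ∎

Let $Z$ be a non-empty reduced stack. It has a dense open substack which is a gerbe [SP, Tag 06RC]. So there are:

1) a non-empty smooth open substack $Z^\circ$, which is a gerbe over a smooth integral affine scheme $S_0$;
2) a connected finite étale cover $S\to S_0$;
3) a smooth group scheme $G$ over $S$ with $Z^\circ\times_{S_0}S\cong[S/G]$.

We call the finite étale surjection $[S/G]\to Z^\circ$ a *generic presentation* of $Z$. After shrinking $S_0$ and enlarging the cover $S$, any finitely presented structure on the geometric generic fibre of $G$ extends over $S$. We refer to this as *spreading out*.

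## 2. Gluing along a stratification

For an abelian scheme $A$ over a $k$-scheme $S$, let $p:E(A)\to S$ be its universal vector extension. By [La, Théorème 2.4.1], the derived direct image is
$$p_*\mathcal O_{E(A)}=\mathcal O_S.\tag{2}$$

**Proposition 2.1.** *Assume that every stabilizer of a stack $X$ has a normal subgroup $B$ such that:*

1) *the quotient by $B$ is affine;*
2) *there is a homomorphism $B\to E(A)$ with affine kernel, for some abelian variety $A$.*

*Then $X$ is concentrated.*

*Proof.* *First step: if a closed substack $Z$ and its complement $U$ are concentrated, then so is $X$.* Let $F$ be a quasi-coherent sheaf. The complex $\Gamma_ZF$ lies in a finite range of degrees which does not depend on $F$. Its cohomology sheaves are filtered unions of finite extensions of sheaves on $Z$. Cohomology commutes with filtered colimits of quasi-coherent sheaves, so the claim follows from (1).

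By noetherian induction, it now suffices to treat $X^\circ$ for a generic presentation $[S/G]\to X^\circ$ of a reduced $X$. The trace makes any sheaf on $X^\circ$ a direct summand of a direct image from $[S/G]$. So it suffices to treat $[S/G]$. We spread out $B$, the affine group $G/B$ and the homomorphism $B\to E:=E(A)$.

*Second step: $[S/E]$ is concentrated.* Let $F$ be a quasi-coherent sheaf on $[S/E]$, and consider the simplicial scheme $E^\bullet$ attached to $S\to[S/E]$. By (2) we have $R\Gamma(E^n,F)=\Gamma(S,F)$ for all $n$, and the codegeneracy maps are isomorphisms. This cosimplicial module is therefore constant, and $F$ has no higher cohomology.

*Third step: $[S/G]$ is concentrated.* By (S2), the morphism $[S/B]\to[S/E]$ is concentrated, and hence so is the stack $[S/B]$. The morphism $[S/G]\to[S/(G/B)]$ pulls back over $S$ to $[S/B]\to S$, so it is concentrated. Its target is concentrated by (S2). ∎

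The use of Chevalley's theorem in the next proof comes from [HR1].

**Proposition 2.2.** *Let $X$ be any stack and let $M\in\operatorname{QCoh}(X)$. If $R\Gamma(X,F\otimes M)=0$ for all $F\in\operatorname{Coh}(X)$, then $M=0$.*

*Proof.* By the projection formula, the hypothesis passes to $i^*M$ for every closed immersion $i$. We argue by noetherian induction. By Lemma 1.3 we may assume that $X$ is reduced.

Take a generic presentation $[S/G]\to U$ of $X$. By Chevalley's theorem and spreading out, $G$ has a smooth affine subgroup $L$ with $G/L$ proper over $S$. Then $r:[S/L]\to U$ is representable, smooth, proper and surjective.

The induction hypothesis and Lemma 1.3 give $M=j_*j^*M$. Coherent sheaves on $U$ extend to $X$, so $j^*M$ satisfies the hypothesis on $U$. For $F\in\operatorname{Coh}([S/L])$ we get
$$R\Gamma([S/L],F\otimes r^*j^*M)=R\Gamma(U,r_*F\otimes j^*M)=0 .$$
By (S1)–(S3), perfect complexes generate $\operatorname{QCoh}([S/L])$. Hence $r^*j^*M=0$, and so $M=0$. ∎

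## 3. A concentrated gerbe over a proper cover

### 3.1. Stabilizers along an arc

Let $\Omega$ be an algebraically closed extension of $k$. Put $O=\Omega[[t]]$ and $K=\Omega((t))$. A subscript $0$ denotes the special fibre over $O$.

**Lemma 3.1.** *Let $X$ be a smooth stack, let $x\in X(O)$, and let $H$ be the group algebraic space of automorphisms of $x$. Every torsion point $g$ of $(H_0)_{\rm ant}$ lifts to a torsion element of $H(O)$.*

*Proof.* Let $g^n=1$, and let $x_m$ be the reduction of $x$ modulo $t^m$. Assume that $g$ has been lifted to $g_m\in\operatorname{Aut}(x_m)$ with $g_m^n=1$.

The isomorphism classes of liftings of $x_m$ to $O/t^{m+1}$ form a torsor under the tangent space of $X$ at $x_1$. The element $g_m$ acts on this torsor by an affine map, whose linear part is the action of $g$ on the tangent space. That action is trivial, because $g\in(H_0)_{\rm ant}$. So $g_m$ acts by a translation of finite order, that is, trivially.

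In particular $g_m$ fixes the class of $x_{m+1}$, and so it lifts to $\operatorname{Aut}(x_{m+1})$. The preimage of $\langle g_m\rangle$ in this group is an extension of a finite group by the $\mathbf Q$-vector space $\operatorname{Lie}H_0$. It splits, which gives a lifting $g_{m+1}$ with $g_{m+1}^n=1$. Since $O$ is complete, the $g_m$ define an element of $H(O)$ of order dividing $n$. ∎

**Lemma 3.2.** *Let $N$ be a flat quasi-separated group algebraic space of finite type over $O$. If $N_K$ is affine, then so is $N_0$.*

*Proof.* The closure $N'$ of the unit of $N_K$ is a flat normal subgroup with finite special fibre. The quotient $N/N'$ is flat, separated and of finite type. It is a scheme by [An, Théorème 4.B], and it is affine by [An, Proposition 2.3.1], since its generic fibre is affine. Thus $N_0$ is an extension of an affine group by a finite group. ∎

### 3.2. Rigidified line bundles

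Let $\mathcal A'\to T$ be a semi-abelian scheme with zero section $e$, and put $\omega=e^*\Omega^1_{\mathcal A'/T}$. A line bundle $\mathcal L$ on $\mathcal A'$ is *rigidified* if $e^*\mathcal L$ is given a trivialization. The extensions of this trivialization to the first infinitesimal neighbourhood of $e$ form an $\omega$-torsor $\lambda(\mathcal L)$ over $T$. The construction $\lambda$ commutes with base change and takes tensor products to sums of torsors.

The next lemma is a standard argument from the theory of Néron models.

**Lemma 3.3.** *Let $T$ be a regular noetherian algebraic space, and let $T^\circ$ be a dense open subspace over which $\mathcal A'$ is proper. Restriction to $T^\circ$ is an equivalence on rigidified line bundles, and these have no non-trivial automorphisms.*

*Proof.* We may assume that $T$ is affine. An automorphism is trivial over $T^\circ$ by properness, and hence everywhere by density.

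An isomorphism over $T^\circ$ is a rational section of a rigidified line bundle. Since $\mathcal A'\to T$ is smooth with connected fibres, its divisor is the pullback of a divisor on $T$. Restricting along $e$ shows that this divisor is zero, so the isomorphism extends.

Finally, a line bundle over $T^\circ$ extends to some $\mathcal L$ on the regular scheme $\mathcal A'$. Tensoring with the pullback of $e^*\mathcal L^{-1}$ extends the rigidification. ∎

We need three facts on abelian varieties.

(A1) *Gabber's lemma* [De]. Let $A'$ be an abelian scheme over an integral $k$-variety $S$. After replacing $S$ by a finite étale cover of a dense open subset, $A'$ extends to a semi-abelian scheme over a projective compactification of $S$.

(A2) Let $A$ be an abelian variety over $K$ whose dual extends to a semi-abelian scheme $\mathcal A'$ over $O$. The identity component $\mathcal A$ of the Néron model of $A$ is semi-abelian, and the Poincaré biextension extends to a biextension $\mathcal P$ on $\mathcal A\times_O\mathcal A'$. The abelian quotients $\overline A$ of $\mathcal A_0$ and $\overline A'$ of $\mathcal A'_0$ are dual, and $\mathcal P_0$ is the pullback of their Poincaré biextension. See [SGA7, VIII.7.1 and IX.5.4] and [FC, II.2].

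(A3) Applying $\lambda$ to the Poincaré biextension on $\overline A\times\overline A'\to\overline A$ gives the universal vector extension $E(\overline A)$ [MM, I.2.6].

### 3.3. Construction of the gerbe

**Theorem 3.4.** *For every stack $X$ there are morphisms*
$$\widetilde X\xrightarrow{\ \pi\ }X'\xrightarrow{\ f\ }X$$
*such that:*

1) *$X'$ is smooth, and $f$ is schematic, proper and surjective;*
2) *$\pi$ is a gerbe banded by a vector bundle;*
3) *$\widetilde X$ is concentrated.*

*Proof.* We treat the irreducible components separately, so we may assume that $X$ is reduced and irreducible.

*First step: construction of $X'$.* Take a generic presentation of $X$, spread out, and replace the group by its identity component. We get a finite étale cover $U=[S/G]$ of a dense open substack of $X$. Here $G$ has connected fibres, and there is a surjection $\alpha:G\to A$ onto an abelian scheme, with affine kernel. By (A1) we may assume that $A^\vee$ extends to a semi-abelian scheme $\mathcal A'$ over a projective compactification $\overline S$ of $S$.

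By Zariski's main theorem [LM, 16.5], $U$ is open in a stack $X_1$ which is finite over $X$. Let $X_2\subseteq X_1\times\overline S$ be the reduced closure of the graph of $U\to S$. Let $X'\to X_2$ be the functorial resolution of singularities [Te], which is an isomorphism over $U$. Then 1) holds, $U$ is dense in $X'$, and $X'$ maps to $\overline S$. We pull back $\mathcal A'$ and $\omega$ along this map.

*Second step: construction of $\widetilde X$.* Let $V\to X'$ be a smooth affine cover and put $R=V\times_{X'}V$. The homomorphism $\alpha$ defines an $A$-torsor on $U$. Torsors under an abelian variety over a field have finite order. So, after replacing $\alpha$ by a positive multiple, this torsor has a section over a dense open subset $V^\circ$ of $V$ lying over $U$. The kernel of $\alpha$ is still affine.

The section defines a cocycle
$$c:R^\circ=V^\circ\times_{X'}V^\circ\to A,\qquad c(rr')=c(r)+c(r'),$$
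which agrees with $\alpha$ on stabilizers. Pulling back the Poincaré bundle along $c$ gives a rigidified line bundle on $\mathcal A'_{R^\circ}$. The space $R$ is smooth and $R^\circ$ is dense in it. By Lemma 3.3, the bundle extends to a rigidified bundle $\mathcal L$ on $\mathcal A'_R$.

Let $\mathrm m:R\times_VR\to R$ be the composition law. Lemma 3.3, applied to $R\times_VR$, gives a unique isomorphism
$$\mu:\mathrm{pr}_1^*\mathcal L\otimes\mathrm{pr}_2^*\mathcal L\cong \mathrm m^*\mathcal L .$$
By uniqueness over $R\times_VR\times_VR$, it is associative. Thus $\lambda(\mu)$ makes $\widetilde R=\lambda(\mathcal L)$ into a smooth groupoid over $V$, which is a central extension of $R$ by $\omega$. Put $\widetilde X=[V/\widetilde R]$. Then $\widetilde X\times_{X'}V=[V/\omega]$, and 2) holds.

It remains to check the hypothesis of Proposition 2.1 for $\widetilde X$. Fix $v\in V(\Omega)$, and extend it to an arc $\operatorname{Spec}O\to V$ whose generic point lies in $V^\circ$. Let $H$ be the automorphism group of the resulting object of $X'(O)$. Then $H_0$ is the stabilizer of $v$ in $X'$, and $H_K$ is connected. Put $B=(H_0)_{\rm ant}$. We use the notation of (A2) for $A_K$ and $\mathcal A'_O$.

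*Third step: there is a homomorphism $B\to\overline A$ with affine kernel.* The closure of $H_K$ in $H$ is a flat subgroup, hence smooth. Removing the non-identity components of its special fibre gives a smooth group $\mathcal G$ with connected fibres. By Lemma 3.1, the torsion points of $B$ lie in the closure of $H_K$. By Lemma 1.5 we get $B\subseteq\mathcal G_0$.

The Néron mapping property extends $c:H_K\to A_K$ to a homomorphism $\gamma:\mathcal G\to\mathcal A$. Let $N\subseteq\mathcal G$ be the closure of the affine group $\ker\gamma_K$. By Lemma 3.2, $N_0$ is affine.

Let $B'$ be the anti-affine part of $B\cap\ker\gamma_0$, and let $g$ be a torsion point of $B'$. By Lemma 3.1 it lifts to a torsion element $\tilde g$ of $H(O)$, which lies in $\mathcal G(O)$. Then $\gamma(\tilde g)$ is a torsion section of $\mathcal A$ with zero reduction. The groups $\mathcal A[n]$ are étale and separated, so $\gamma(\tilde g)=0$. Therefore $g\in N_0$.

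By Lemma 1.5, $B'$ is contained in the affine group $N_0$, so it is trivial. Thus $B\cap\ker\gamma_0$ is affine. The kernel of $\mathcal A_0\to\overline A$ is a torus, so the composition $B\to\overline A$ has affine kernel.

*Fourth step: the stabilizer of $v$ in $\widetilde X$.* This group is an extension of $H_0$ by $\omega_v$. Let $\widetilde B$ be the preimage of $B$ in it. It is a normal subgroup, with affine quotient $H_0/B$.

The pullback of $\mathcal L$ along $\mathcal G\to R$ and the pullback of $\mathcal P$ along $\gamma$ agree over the generic fibre. The spaces $\mathcal G$ and $\mathcal G\times_O\mathcal G$ are regular. By Lemma 3.3, the two bundles are isomorphic, compatibly with their multiplicative structures.

Now restrict to $B\subseteq\mathcal G_0$ and use (A2) and (A3). We find that $\widetilde B$ is obtained from $E(\overline A)$ by pulling back along $B\to\overline A$ and pushing out along the injection $\omega_{\overline A'}\to\omega_v$. A linear retraction of this injection gives a homomorphism $\widetilde B\to E(\overline A)$ lying over $B\to\overline A$. Its kernel is closed in an extension of $\ker(B\to\overline A)$ by $\omega_v$, so it is affine. Proposition 2.1 now gives 3). ∎

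## 4. D-modules and ind-coherent sheaves

**Theorem 4.1.** *For every stack $X$, the categories $\operatorname{IndCoh}(X)$ and $\operatorname{D-mod}(X)$ are compactly generated.*

*Proof.* Take $\widetilde X\to X'\to X$ as in Theorem 3.4. Locally on $X'$, the morphism $\pi$ is the classifying stack of a power of $\mathbb G_a$. So it is concentrated, and $\pi_*$ preserves $\operatorname{Coh}$ by Lemma 1.4.

Let $F\in\operatorname{Coh}(\widetilde X)$. Since $X'$ is smooth, $\pi_*F$ is perfect. Let $C_F$ be its dual. For $M\in\operatorname{QCoh}(X')$, the projection formula gives
$$R\operatorname{Hom}(C_F,M)=R\Gamma(X',\pi_*F\otimes M)=R\Gamma(\widetilde X,F\otimes\pi^*M).$$
The right-hand side preserves coproducts in $M$, because $\widetilde X$ is concentrated. So $C_F$ is compact. If the right-hand side vanishes for all $F$, then $\pi^*M=0$ by Proposition 2.2, and hence $M=0$.

Thus $\operatorname{QCoh}(X')$ is compactly generated, and by (S3) so is $\operatorname{IndCoh}(X')$. We conclude by applying Lemma 1.1 to the functors of (S4) and (S5). ∎

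## 5. Quasi-coherent sheaves as a smashing subcategory

By (S3) and Theorem 4.1, Proposition 1.2 applies to $\mathcal D=\operatorname{QCoh}(X)$. It remains to construct compact objects supported on a single stratum of a possibly singular $X$. The truncation of the Koszul complex used for this is due to J.-P. Serre [Se, Chapter IV].

**Proposition 5.1.** *Let $Z$ be a non-empty reduced closed substack of a stack $X$. After removing from $X$ a proper closed subset of $Z$, the category $\operatorname{QCoh}_Z(X)$ is generated by compact objects of $\operatorname{QCoh}(X)$.*

*Proof.* We may assume that $[S/G]=Z\times_{S_0}S\to Z$ is a generic presentation, and we may shrink $S_0$ whenever we wish. The stack $[S/G]$ is closed in $X\times S$. Let $\mathcal I$ be its ideal and put $\mathrm{gr}^n=\mathcal I^n/\mathcal I^{n+1}$. We may assume that $\mathrm{gr}^1$ is locally free, of rank $m$.

The Koszul homology of the finitely generated $\operatorname{Sym}(\mathrm{gr}^1)$-module $\bigoplus\mathrm{gr}^n$ is coherent on $[S/G]$. So we can fix $N\ge m+2$ such that
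$$0\to\Lambda^m\mathrm{gr}^1\otimes\mathrm{gr}^{n-m}\to\dots\to\mathrm{gr}^1\otimes\mathrm{gr}^{n-1}\to\mathrm{gr}^n\to0\tag{3}$$
is exact for all $n\ge N$. Let $X_N\subseteq X\times S$ be defined by $\mathcal I^N$. We may assume that $\mathrm{gr}^n$ pulls back to a free module on $S$ for $n<N$.

*First step: a quotient stack $Y$ over $X_N$.* The smooth representable morphism $S\to[S/G]$ lifts to a smooth morphism $T\to X_N$. Indeed, the successive obstructions lie in $H^2$ of quasi-coherent sheaves on the affine scheme $S$ [Ol, Theorem 1.4]. The scheme $T$ is a nilpotent thickening of $S$, with ideal $J=\mathcal I\mathcal O_T$. It is finite and free over $S$, and so are the modules $J^n/J^{n+1}$.

Let $\Gamma_0$ be the functor which sends an $S$-scheme $S'$ to the endomorphisms of $T_{S'}$ over $X_N\times_SS'$. Reduction modulo $\mathcal I$ gives a map $\Gamma_0\to G$. By flatness, every such endomorphism is then invertible, so $\Gamma_0$ is a group.

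The functor $\Gamma_0$ is the Weil restriction along $T\to S$ of the smooth $T$-scheme $T\times_{X_N}T$, which is a thickening of $G$. Over an affine open subset of $G$, it is the Weil restriction of an affine scheme. So $\Gamma_0\to G$ is affine and of finite type. By smoothness, it is surjective on points with values in affine schemes.

Choose a surjection $\sigma:\mathcal O_T^m\to J$ lifting a basis of $J/J^2$. Let $\Gamma$ be the group of pairs $(\varphi,a)$, where $\varphi\in\Gamma_0$ and $a:\varphi^*\mathcal O_T^m\cong\mathcal O_T^m$ satisfies $\sigma a=\varphi^*\sigma$. It is affine and of finite type over $\Gamma_0$. Over an affine base, every $\varphi$ admits a linear map $a$ with $\sigma a=\varphi^*\sigma$. This map is invertible, because it is so modulo $J$.

Hence $\Gamma\to G$ is surjective, with affine kernel $\Delta$. After shrinking $S_0$, the groups $\Gamma$ and $\Delta$ are smooth, and $\Delta$ satisfies the hypothesis of Lemma 1.4.

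Put $Y=[T/\Gamma]$. The morphism $Y\to X_N$ is smooth and surjective, since $T\to X_N$ is. Its reduction modulo $\mathcal I$ is $[S/\Gamma]\to[S/G]$, whose fibre over $S$ is $[S/\Delta]$. Let $h:Y\to X$ be the natural morphism. We have the following properties.

a) The map $\sigma$ descends to a surjection $\mathcal V\to\mathcal I\mathcal O_Y$, with $\mathcal V$ a vector bundle of rank $m$.

b) The morphism $h$ is concentrated, by (S2), and $h_*$ preserves $\operatorname{Coh}$. For the latter, filter by the powers of $\mathcal I$ and use Lemma 1.4 and the finiteness of $[S/G]\to X$.

c) The category $\operatorname{QCoh}(Y)$ is compactly generated. Indeed, $Y$ is affine over the smooth stack $[S/\Gamma]$, so Theorem 4.1, (S3) and Lemma 1.1 apply.

*Second step: a truncated Koszul complex.* Let $\mathcal K\in\operatorname{Coh}(Y)$ be the quotient of the Koszul complex of $\mathcal V\to\mathcal O_Y$ with terms
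$$\mathcal K^{-i}=\Lambda^i\mathcal V/\mathcal I^{N-i}\Lambda^i\mathcal V,\qquad 0\le i\le m .$$

Let $\operatorname{Spec}D\to X$ be smooth. Smooth algebras lift Zariski locally along surjections of rings. So $Y\times_X\operatorname{Spec}D$ has a smooth cover by charts $\operatorname{Spec}D'/I^N$, where $D'$ is smooth over $D\otimes_k\mathcal O(S)$ and $I=\mathcal ID'$. We may assume that $\mathcal V$ is free on such a chart. Lift the components of $\sigma$ to $g_1,\dots,g_m\in I$. By Nakayama's lemma they generate $I$ after inverting an element of $1+I$, which does not change the chart.

We claim that the surjection from the Koszul complex $\operatorname{Kos}(g;D')$ to the restriction of $\mathcal K$ is a quasi-isomorphism. For $n\ge N$, let $F^n$ be the subcomplex with term $I^{n-i}\Lambda^i(D'^m)$ in degree $-i$. The kernel of our surjection is $F^N$.

The $g_i$ give a basis of $I/I^2$. So $F^n/F^{n+1}$ is a flat pullback of (3), and it is acyclic. Thus every cycle of $F^N$ is, modulo boundaries, in $I^rF^N$ for every $r$. By Krull's intersection theorem, its class is killed by an element of $1+I$. It is also killed by each $g_i$, since exterior multiplication by the $i$th basis vector preserves $F^N$. So $F^N$ is acyclic, which proves the claim.

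Consequently, for every complex $M$ of $D$-modules, on this chart we have
$$\mathcal K\otimes h^*M\cong\operatorname{Kos}(g;D')\otimes_DM.\tag{4}$$

*Third step: the generators.* For a compact object $Q$ of $\operatorname{QCoh}(Y)$, put $P_Q=h_*(Q^\vee\otimes\mathcal K)$. By b), it lies in $\operatorname{Coh}(X)$, and it is supported on $Z$.

Let $M$ be a $D$-module. By (4), the complex $Q^\vee\otimes\mathcal K\otimes h^*M$ is bounded below independently of $M$. By flat base change and the projection formula, so is $P_Q\otimes M$. Hence $P_Q$ has finite Tor-dimension, and it is perfect. For $M\in\operatorname{QCoh}(X)$ we get
$$R\operatorname{Hom}(P_Q^\vee,M)=R\Gamma(X,P_Q\otimes M)=R\operatorname{Hom}(Q,\mathcal K\otimes h^*M).$$
So $P_Q^\vee$ is compact.

Finally, let $M\in\operatorname{QCoh}_Z(X)$ be right orthogonal to the shifts of all the $P_Q^\vee$. By c), $\mathcal K\otimes h^*M=0$. The module $D'/I$ is a direct summand of $D'/I\otimes\operatorname{Kos}(g;D')$. So (4) shows that the pullback of $M$ to $[S/\Gamma]$ vanishes. Since $[S/\Gamma]\to Z$ is smooth and surjective, the pullback of $M$ to $Z$ vanishes. By Lemma 1.3, $M=\Gamma_ZM=0$. ∎

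**Theorem 5.2.** *For every stack $X$ and every closed subset $Z$, the category $\operatorname{QCoh}_Z(X)$ is generated by compact objects of $\operatorname{QCoh}(X)$.*

*Proof.* We use noetherian induction on $Z\neq\emptyset$. Let $W\subsetneq Z$ be the closed subset removed in Proposition 5.1, and put $U=X\setminus W$. By induction, $\operatorname{QCoh}_W(X)$ is generated by a set $\mathcal S$ of compact objects.

Apply Proposition 1.2 to $\operatorname{QCoh}(X)\subseteq\operatorname{IndCoh}(X)$ and to the TTF triple of $W$. For each compact generator $P$ of $\operatorname{QCoh}_{Z\cap U}(U)$, we get a compact object $C_P$ on $X$ with $j^*C_P\cong P\oplus P[1]$. It is supported on $Z$.

Let $M\in\operatorname{QCoh}_Z(X)$ be right orthogonal to the shifts of $\mathcal S$ and of all the $C_P$. Then $\Gamma_WM=0$, so $M=j_*j^*M$. By adjunction, $j^*M$ is right orthogonal to the shifts of all the $P$. Hence $M=0$. ∎

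**Corollary 5.3.** *Let $X$ be a quasi-compact and quasi-separated algebraic stack over $\mathbf Q$. The following assertions hold:*

1) *$\operatorname{QCoh}(X)$ is compactly generated.*
2) *Every closed subset with quasi-compact complement is the support of a compact object.*
3) *If $X$ is noetherian, the TTF triples on $\operatorname{QCoh}(X)$ whose first class is a tensor ideal are in bijection with the specialization closed subsets of $X$.*

*Proof.* By [Ry], $X$ is a limit of stacks $X_\nu$ of finite type over $\mathbf Q$, with affine transition morphisms. By Lemma 1.1, pullback along $X\to X_\nu$ preserves compact generators. So 1) follows from Theorem 5.2.

A closed subset as in 2) comes from some $X_\nu$. Taking direct sums, we may assume that $X$ is of finite type and that the subset $Z$ is irreducible. The compact generators of $\operatorname{QCoh}_Z(X)$ cannot all have zero fibre at the generic point of $Z$, since $\mathcal O_Z$ lies in the localizing subcategory they generate. So one of them has support $Z$.

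Assertions 1) and 2) give the Thomason condition of [HR3]. For a noetherian stack satisfying it, [HR3, Theorem B] identifies the smashing tensor ideals with the specialization closed subsets. This gives 3). ∎
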